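\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\newcommand{\A}{\mathbb A}\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}
\newcommand{\VV}{\mathbb V}\newcommand{\DD}{\mathbb D}\newcommand{\BB}{\mathbb B}
\newcommand{\M}{\mathcal M}\newcommand{\N}{\mathcal N}\newcommand{\ZZ}{\mathcal Z}
\newcommand{\OO}{\mathcal O}\newcommand{\LL}{\mathcal L}\newcommand{\PP}{\mathcal P}
\newcommand{\KK}{\mathcal K}\newcommand{\CC}{\mathcal C}\newcommand{\WW}{\mathcal W}
\newcommand{\Ob}{\breve O}\newcommand{\e}{\varepsilon}\newcommand{\dia}{\diamond}
\newcommand{\fl}{\mathfrak l}\newcommand{\fS}{\mathfrak S}\newcommand{\fa}{\mathfrak a}
\newcommand{\fd}{\mathfrak d}\newcommand{\fm}{\mathfrak m}\newcommand{\sq}{\mathsf q}
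\newcommand{\Lt}{\otimes^{\mathbb L}}\newcommand{\degh}{\widehat{\deg}\,}
\newcommand{\Np}{\mathrm N\mathfrak p}\newcommand{\UU}{\mathrm U}
\newcommand{\nai}{\mathrm{naive}}\newcommand{\red}{\mathrm{red}}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Fil}{Fil}\DeclareMathOperator{\Herm}{Herm}
\DeclareMathOperator{\Int}{Int}\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Nm}{Nm}\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Spf}{Spf}\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\pr}{pr}\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Pic}{Pic}\DeclareMathOperator{\GL}{GL}
\newcommand{\Part}[1]{\bigskip\centerline{\bf\large #1}}
\begin{document}
\title{Special cycles on unitary Shimura varieties: arbitrary ramification and arbitrary level}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\centerline{\bf Abstract}
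Let $L$ be any integral hermitian lattice of signature $(n-1,1)$ over any imaginary quadratic field. We prove the arithmetic Siegel--Weil formula on an integral model of the associated Shimura variety, for all positive definite Fourier coefficients and all cosets of $L$ in its dual. Thus the level may be arbitrarily deep at every prime, the tamely and wildly ramified ones included. For the cycles defined by Kudla and Rapoport we deduce that the formula holds after adding finitely many genus theta series. This extends their main theorem to all positive definite matrices and all discriminants.

\section{Introduction}

This paper takes up the main theorem of Kudla and Rapoport \cite{KR2}. Its aims are to\\
$\bullet$ attach integral models and special cycles to an arbitrary lattice of signature $(n-1,1)$,\\
$\bullet$ identify their intersection numbers, for every positive definite fundamental matrix, with Fourier coefficients of the central derivative of an incoherent Eisenstein series, and\\
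$\bullet$ deduce the corresponding statement for the cycles of \cite{KR2} at all primes.

Let $k=\Q(\sqrt\Delta)$ be imaginary quadratic of discriminant $\Delta$, with ring of integers $O$. Let $V$ be a hermitian space of signature $(n-1,1)$, $n\ge2$, and let $L\subset V$ be an $O$-lattice with $(x,x)\in\Z$ for all $x\in L$. Write $L^\vee$ for its dual under $\tr(x,y)$. Let $K\subset\UU(V)(\A_f)$ be the stabilizer of $L$, let $K'$ be the subgroup acting trivially on $L^\vee/L$, and put $d=[K:K']$.

In section 2 we define normal flat stacks $\M'\to\M$ over $O$, of levels $K'$ and $K$. The stack $\M$ carries a CM elliptic curve $E$ and an abelian scheme $A$ with $O$-action, and $\ZZ(T)$ classifies tuples of $O$-linear homomorphisms $E\to A$ with Gram matrix $T$. For unimodular $L$, the stack $\M$ is over $O[\Delta^{-1}]$ a union of components of the stack of \cite{KR2}, and for odd $\Delta$ it is the corresponding Kr\"amer model. Over $\M'$ there is a homomorphism from $A$ to an abelian scheme $A^\dia$ of dimension $2n$. It gives cycles $\ZZ^\dia(T,\xi)$ indexed by tuples $\xi$ of cosets in $L^\vee/L$, which extend the usual weighted cycles on the generic fiber.

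For $T>0$ of size $n$, let $\degh\ZZ(T)$ and $\degh\ZZ^\dia(T,\xi)$ be the contributions of $T$ to the derived intersection of $n$ special divisors, see \eqref{deg}. Let $E(z,s,\xi)$ be the incoherent Eisenstein series on $\UU(n,n)$ formed as in \cite[\S9]{KR2} from the characteristic function of $\xi+\widehat L^n$.

\begin{theo}\label{main}
There is a constant $C\ne0$, depending only on $L$ and given in \eqref{const}, such that for all $T\in\Herm_n(k)_{>0}$ and all $\xi\in(L^\vee/L)^n$,
$$E'_T(z,0,\xi)=d^{-1}C\cdot\degh\ZZ^\dia(T,\xi)\cdot q^T.$$
\end{theo}

As $L$ shrinks, the groups $K'$ become arbitrarily small and the cosets $\xi+\widehat L^n$ span all Schwartz functions on $V(\A_f)^n$. So there is no restriction on the field, the level or the Schwartz function.

The pullback of $\ZZ(t)$ to $\M'$ differs from $\ZZ^\dia(t,0)$ by vertical components, and these produce correction terms. For $p$ nonsplit in $k$, let $V^{(p)}$ be the positive definite space isometric to $V$ at all finite places except $p$. For a positive definite lattice $M$, let $r_{\rm gen}(T,M)$ be the representation number of $T$ by the genus of $M$, \cite[\S7]{KR2}.

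\begin{theo}\label{mainKR}
For each nonsplit prime $p$ dividing $[L^\vee:L]$ there are finitely many integral lattices $L_{p,j}\subset V^{(p)}$, isometric to $L$ away from $p$, and numbers $c_{p,j}\in\Q$, such that for all $T\in\Herm_n(k)_{>0}$,
$$\degh\ZZ(T)\cdot q^T=C^{-1}E'_T(z,0,0)+\sum_{p,j}c_{p,j}\,r_{\rm gen}(T,L_{p,j})\log p\cdot q^T.$$
In particular the numbers $\degh\ZZ(T)$ are the positive definite Fourier coefficients of a nonholomorphic hermitian modular form of weight $n$.
\end{theo}

Here is how this compares with earlier work. Kudla and Rapoport \cite[Theorem 11.9]{KR2} treat unimodular $L$ and those $T$ for which $\ZZ(T)$ is zero-dimensional and lies over an odd inert prime. Li and Zhang \cite{LZ} removed the condition on the dimension, and also treated almost self-dual lattices. For maximal parahoric level at odd inert primes see Cho--He--Zhang \cite{CHZ} and Luo \cite{Luo}, and for Iwahori level see \cite{CHLZ}. At odd ramified primes, the exotic smooth models were treated by Li--Liu \cite{LL} and Yao \cite{Yao}, and the Kr\"amer model by He--Li--Shi--Yang \cite{HLSY}. The last paper is the closest to ours. It gives the part of Theorem \ref{mainKR} at odd primes for unimodular $L$, with explicit $c_{p,j}$, and hence all $T>0$ when $\Delta\equiv1\bmod 8$. All these results assume that $p$ is odd and that the level at $p$ is the stabilizer of a vertex lattice or of a chain of such lattices. We remove both assumptions.

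The proof has two steps. In the first we take $L_p$ self-dual for the trace form, and give an argument which is uniform in the extension $k_p/\Q_p$; for odd $p$ the outcome is in \cite{LZ,LL}. We show that the primitive parts of both sides satisfy one family of linear relations, and that these relations determine them. The use of Fourier analysis and of horizontal lattices comes from \cite{LZ}, and the relations are a form of the constancy of partial Fourier transforms in \cite{HLSY}. The interplay of local and global modularity appears in \cite{ZZ,MZ,Luo}. In the second step we glue $L$ to a definite lattice of rank $n$ to get a lattice of rank $2n$ which is self-dual at $p$. This way of defining integral cycles is taken from the orthogonal case \cite{AGHM}, and gluing in rank one is used in \cite{LZ}. We show that the resulting cycle has no excess component, and that the two extensions of a special divisor differ only inside the supersingular locus, with multiplicities given by Schwartz functions.

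Three things are not done here. We do not compute the $c_{p,j}$. We do not consider singular $T$ or archimedean contributions. And, unlike most of the papers above, we work over $\Q$ only.

Part I contains the definitions, Part II the geometry at a nonsplit prime, and Part III the representation densities. The theorems are proved in Part IV, and Part V specializes them to the setting of \cite{KR2}.

\medskip
\centerline{\it Notation and conventions}

Put $\delta=\sqrt\Delta$, and let $h_k$ and $w_k$ be the class number and the number of units. A hermitian lattice $M$ is \emph{integral} if all $(x,x)$ are integers. It is \emph{self-dual} if it is integral and $M=M^\vee$. The lattices called self-dual in \cite{KR2} are called \emph{unimodular} here; the two notions differ at ramified primes. Let $H$ be the self-dual plane with an isotropic basis $e,f$ such that $(e,f)=\delta^{-1}$. An embedding of lattices is \emph{primitive} if its cokernel is torsion free.

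In sections 3--8, $p$ is a nonsplit prime, possibly $2$, and $\mathfrak p$ is the prime above it. Put $F=k_p$, with uniformizer $\pi$ and different $\fd$. Let $\Ob$ be the ring of integers of the completed maximal unramified extension of $F$, let $\kappa$ be its residue field, and let $W=W(\kappa)$. The standard character $\psi$ of $\Q_p$ has kernel $\Z_p$. If $f$ is a function on the lattices in a hermitian space which vanishes on nonintegral ones, we define $f^\circ$ by $f(M)=\sum_{M'\supset M}f^\circ(M')$. We write $\mu(M'/M)$ for the M\"obius function.

\Part{Part I: Integral models and special cycles}

\section{The global moduli problem}

\subsection{}
Write $O=\Z[\zeta]$. For an $O$-scheme $S$ put $\e=\zeta\otimes1-1\otimes\zeta\in O\otimes\OO_S$. The stack $\M_0$ of CM elliptic curves is finite \'etale over $O$, and a geometric fiber has $h_k$ points with $w_k$ automorphisms each. Let $\M^\nai$ classify $(E,A,\iota,\lambda)$, where $E$ is in $\M_0$, $(A,\iota)$ is an abelian scheme with $O$-action satisfying the signature condition $(n-1,1)$ of \cite[\S2]{KR2}, and $|\Delta|\lambda$ is a polarization whose Rosati involution is conjugation on $O$. The formula $(x,y)=\lambda_E^{-1}y^\vee\lambda x$ defines a positive definite form on $\Hom_O(E,A)$. In characteristic zero it also defines a form on the \emph{Tate lattice} $\mathcal H=\Hom_O(TE,TA)$.

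Let $M_L$ be the open and closed part of the generic fiber where $\mathcal H\simeq\widehat L$. On it, $\e\Lie A$ is a line. Let $\M=\M_L$ be the normalization in $M_L$ of the bundle of lines $\mathbb P(\Lie A)$ over $\M^\nai$. It carries a line subbundle $\LL\subset\Lie A$, and $\e\Lie A\subset\LL$ by flatness.

\subsection{}
Let $B$ be an integral local lattice, and let $B^-$ be $B$ with the form negated. Then
\begin{equation}\label{glue}
\widetilde B=\{(u,v)\in B^\vee\oplus(B^-)^\vee\mid u-v\in B\}
\end{equation}
is self-dual, and contains $B$ and $B^-$ primitively. Choose a positive definite integral lattice $L_1\subset V_1$ with $L_{1,p}\simeq L_p^-$ for all $p$ dividing $[L^\vee:L]$. This is possible, since the product formula can be arranged at one further inert prime. Let $L^\dia\subset V\oplus V_1$ be $\widetilde{L_p}$ at these $p$, and $L_p\oplus L_{1,p}$ elsewhere.

Let $M'_L\to M_L$ be the \'etale cover of degree $d$ classifying those isomorphisms $L^\vee/L\simeq\mathcal H^\vee/\mathcal H$ which come from isometries $\widehat L\simeq\mathcal H$. Over it, $L^\dia$ determines an isogeny $A\times(L_1\otimes_OE)\to A^\dia$ and a map to $M_{L^\dia}$. Let $\M'$ be the normalization of $\M_L\times_{\M_0}\M_{L^\dia}$ in $M'_L$. The isogeny extends to $\M'$ by normality. Both projections from $\M'$ are proper, because good reduction passes to isogenous varieties and to factors. Away from $[L^\vee:L]$, the map $\M'\to\M$ is finite \'etale.

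\subsection{}
For $\xi\in L^\vee$ choose $\xi'\in V_1$ with $\xi+\xi'\in L^\dia$. For a tuple $\xi=(\xi_i)$, let $\ZZ^\dia(T,\xi)\to\M'$ classify tuples $x_i\in\Hom_O(E,A)\otimes\Q$ with Gram matrix $T$ such that each $x_i+\xi_i':E\to A^\dia$ is a homomorphism. This morphism and $\ZZ(T)\to\M$ are finite and unramified, as in \cite[\S2]{KR2}.

Let $D$ denote de Rham homology and $\Fil\subset D$ the Hodge filtration. Then $\Fil E=\e D(E)$. Put $\PP=\mathcal Hom(\Fil E,\LL)$. Suppose that $x:E\to A$ is defined modulo an ideal $I$. By Grothendieck--Messing theory, the obstruction to lifting $x$ modulo $I^2$ is a map $\Fil E\to\Lie A$, and it lands in $\e\Lie A$. It is therefore a section $o(x)$ of $\PP$ modulo $I^2$, whose zero scheme is the locus to which $x$ lifts. We have $o(ax)=\bar a\,o(x)$, and $o(x)$ is functorial in $A$.

By Nakayama's lemma the branches of $\ZZ(t)$, $t>0$, are locally principal. They are divisors on the generic fiber, so they are Cartier divisors. The same holds for $\ZZ^\dia(t,\xi)$. If $T>0$ has size $n$, then $A$ is isogenous to $E^n$ at any point of $\ZZ(T)$ or $\ZZ^\dia(T,\xi)$. As in \cite[\S2]{KR2}, the signature forces the point to be supersingular of nonsplit characteristic. With $t_i$ the diagonal entries of $T$, put
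\begin{equation}\label{deg}
\degh\ZZ(T)=\sum_{\mathfrak p}\chi\big(\ZZ(T)_{\mathfrak p},\OO_{\ZZ(t_1)}\Lt\cdots\Lt\OO_{\ZZ(t_n)}\big)\log\Np .
\end{equation}
Lengths are taken over $O_{\mathfrak p}$, in the sense of stacks. Define $\degh\ZZ^\dia(T,\xi)$ in the same way on $\M'$.

In the next lemma, the dimension of an integral flat $\Ob$-scheme is one more than that of its generic fiber.

\begin{lem}\label{small}
Let $Y$ be a scheme of finite type over $\Ob$ mapping to $\M$, and let $\mathcal G$ be a coherent sheaf on $Y$ with support of dimension $<m$. Then $\mathcal G\Lt\OO_{\ZZ(t_1)}\Lt\cdots\Lt\OO_{\ZZ(t_m)}$ has class zero in the Grothendieck group of coherent sheaves on $Y\times_\M\ZZ(t_1)\times_\M\cdots\times_\M\ZZ(t_m)$.
\end{lem}
\begin{proof}
It suffices to show that one divisor lowers the filtration by dimension. We may take $Y$ integral of dimension $r$ and $\mathcal G=\OO_Y$. On a component of $Y\times_\M\ZZ(t)$ of dimension $r$ the local equation vanishes, so $\mathrm{Tor}_0$ and $\mathrm{Tor}_1$ have the same generic length. Their difference thus comes from dimension $<r$.
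\end{proof}

\Part{Part II: The supersingular locus}

\section{Uniformization}

Fix $E$ over $\Ob$ and a small neat subgroup $K^p\subset\UU(V)(\A_f^p)$. Fixing $E$ and adding a $K^p$-level structure turns $\M$ and $\M'$ into $\Ob$-schemes $S$ and $S'$. Put $V'=V^{(p)}$, $\VV=V'_p$ and $G=\UU(\VV)$. Vectors of $V'\subset\VV$ are called \emph{rational}. The group $\Gamma=\UU(V')(\Q)\cap K^p$ is discrete, cocompact and torsion free in $G$.

At a supersingular point, $\Hom_O(E,A)\otimes\Q$ is positive definite and isometric to $V$ away from $p$. Hence it is $V'$, and $(A,\iota,\lambda)$ is isogenous to $V'\otimes E$. Let $\N^\nai$ be the Rapoport--Zink space of $p$-divisible groups $(X,\iota,\lambda)$ as in 2.1, with a quasi-isogeny modulo $\pi$ to $\VV\otimes E[p^\infty]$ preserving $\iota$ and $\lambda$. It is formally locally of finite type, its reduced irreducible components are projective, and it uniformizes $\M^\nai$ along this isogeny class \cite[2.16, 2.32, 6.30]{RZ}. Since the isogeny class has been identified directly, these arguments apply to $p=2$ as well.

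On a small affine open $\Spf R\subset\N^\nai$, the group $X$ algebraizes over $\Spec R$. Normalize $\mathbb P(\Lie X)$ in the part of $\Spec R[1/p]$ where the Tate lattice is $L_p$, and complete. Since $R$ is excellent and normalization commutes with regular base change, these pieces glue to a normal formal scheme $\N$ with $G$-action, and the completion of $S$ along its supersingular locus is
\begin{equation}\label{unif}
\UU(V')(\Q)\backslash\,\N\times\UU(V)(\A_f^p)/K^p .
\end{equation}
In the same way we get $\N^\dia$ for $L^\dia$, and $\N'$ for $S'$, with $G$-equivariant maps $\N\leftarrow\N'\to\N^\dia$.

For $x\in\VV$ let $\ZZ(x)\subset\N$ be the locus where $x$ is a homomorphism. Define $\ZZ(M)$ for a lattice $M$ likewise, and write $\ZZ^\dia$ for these loci in $\N^\dia$ and for their pullbacks to $\N'$. As in \cite[\S6]{KR2}, $\ZZ(T)$ is uniformized by the union of the $\ZZ(x)$ over the pairs $(x,g)$ with $x$ a rational tuple of Gram matrix $T$ and $g^{-1}x_i\in\widehat L^p$. For $\ZZ^\dia(T,\xi)$ one takes $\ZZ^\dia(x+\xi')\subset\N'$ and $g^{-1}x_i\in\xi_i+\widehat L^p$.

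\begin{lem}\label{basic}
(i) For $x\ne0$, $\ZZ(x)$ is a Cartier divisor, and $\OO(\ZZ(x))|_{\ZZ(x)}\simeq\PP|_{\ZZ(x)}$.\\
(ii) If $M\subset\VV$ is nondegenerate of rank $n-1$, resp.\ $n$, then $\ZZ(M)$ is a proper $p$-adic formal scheme whose generic fiber is finite and reduced, resp.\ empty.\\
(iii) For a basis $x_1,\dots,x_n$ of a lattice $M\subset\VV$, the number
$$\Int(M)=\chi(\N,\OO_{\ZZ(x_1)}\Lt\cdots\Lt\OO_{\ZZ(x_n)})$$
depends only on the $G$-orbit of $M$.
\end{lem}
\begin{proof}
(i) The section $o(x)$ gives a surjection from $\PP^{-1}$ to the conormal sheaf. So it suffices to show that $x$ does not lift over the whole of a complete local ring $\widehat\OO_{\N,z}$. The vectors which do so span a subspace of $\VV$ invariant under the stabilizer of $z$. This stabilizer has finite index in a compact open subgroup, so it is Zariski dense in $G$. The subspace is thus $0$ or $\VV$. The second case contradicts the signature at a point of characteristic zero.

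(ii) Nearby Gram matrices are equivalent, so after moving $M$ by $G$ we may assume that it has a rational basis. The stabilizer of this basis in $\Gamma$ is finite, hence trivial. So $\ZZ(M)$ is open and closed in the completion of a global cycle along its supersingular locus, which is proper. But the whole special fiber of this cycle is supersingular, since there $A$ is isogenous to $E^{n-1}\times E'$, where $k$ acts on $E'$. The generic fiber is described in \cite[\S3]{KR2}.

(iii) We follow Howard \cite{Ho}. It suffices to replace $x_2$ by $x_2+ax_1$. This does not change the ideal $J$ of $\ZZ(x_1)\cap\ZZ(x_2)$ in $\ZZ(x_1)$. By (i), the homology sheaves of $\OO_{\ZZ(x_1)}\Lt\OO_{\ZZ(x_2)}$ are $\OO_{\ZZ(x_1)}/J$ and $\mathrm{Ann}(J)\otimes\PP^{-1}$. So they do not change either.
\end{proof}

\begin{lem}\label{locconst}
Let $\Sigma$ be an integral projective $\kappa$-scheme mapping to $\N$. The map $x\mapsto\OO(\ZZ(x))|_\Sigma\in\Pic(\Sigma)$, extended by $0\mapsto\PP|_\Sigma$, is locally constant on $\VV$ and trivial outside a compact set.
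\end{lem}
\begin{proof}
The framing is bounded on $\Sigma$. So $\ZZ(x)$ misses $\Sigma$ for large $x$, and the $x$ which are homomorphisms on all of $\Sigma$ form a lattice $M$. On $M$ the value is $\PP|_\Sigma$. For $x\notin M$, $\ZZ(x)$ cuts out a divisor on $\Sigma$ which depends only on $x+M$.
\end{proof}

\section{Deformations and Dieudonn\'e lattices}

The next result is standard for inert $p$. For odd ramified $p$ it is the exotic smoothness used in \cite{LL}. The proof is written so as to include wild ramification; for other $2$-adic cases see \cite{Ki,Ya}.

\begin{prop}\label{smooth}
Let $L_p$ be self-dual. Then $\N$ is closed in $\N^\nai$ and formally smooth of relative dimension $n-1$. On it $\e\Lie X=\LL$, so that $\KK=\Fil\cap\,\e D$ is a hyperplane in $\e D$. Lifts of a point of $\N$ along a small extension of Artin rings correspond bijectively to lifts of $\KK$.
\end{prop}
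\begin{proof}
Let $R$ be a complete local ring of the closure of $M_L$ at a supersingular point. It is reduced, flat and of dimension $n$. We use the equivalence between formal $p$-divisible groups and nilpotent displays $(P,Q,\mathbf F,\mathbf F_1)$. It holds for all $p$, it respects duality, and $P$ is the value of the Dieudonn\'e crystal on the Witt ring \cite{Zi}, \cite[Theorem C, \S2]{Lau}. Write $\sigma$ and $\mathbf V$ for the operators on Witt vectors. The pairing $\beta(v,w)=\langle\delta v,w\rangle_\lambda$ is symmetric. On the Tate module it is a unit multiple of the trace form of $L_p$, hence perfect and even.

\emph{Step 1.} Let $R\to O'$ be a point with values in the integers of a finite extension of $\Ob[1/p]$. By Tate's theorem $\beta$ is perfect on $P$. We claim that it is even. Let $\mathbf C$ be the completed algebraic closure. The Breuil--Kisin--Fargues module of $X_{O_{\mathbf C}}$ is a free $A_{\inf}$-module whose base changes to $W(\mathbf C^\flat)$ and to $A_{\rm crys}$ are $T_pX\otimes W(\mathbf C^\flat)$ and the value of the crystal, compatibly with duality; see \cite[\S14.4]{SW}, \cite[\S4]{ALB}. On this module $\beta(v,v)\in 2W(\mathbf C^\flat)\cap A_{\inf}=2A_{\inf}$. Base change along $A_{\rm crys}\to W(O_{\mathbf C})$ shows that $\beta$ is even over $W(O_{\mathbf C})$. The claim follows, since $W(O')=W(O_{\mathbf C})\cap W(O'[1/p])$. As $W(O')$ is torsion free, the quadratic form $\sq(v)=\beta(v,v)/2$ satisfies
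\begin{equation}\label{quad}
\sq(av)=\Nm(a)\sq(v)\quad(a\in O_F),\qquad \sq(y)=\mathbf V(\sq(\mathbf F_1y))\quad(y\in Q).
\end{equation}

\emph{Step 2.} Over any local base, consider a display with a quadratic form $\sq$ satisfying \eqref{quad} whose polar form is $\beta$. Then $\beta(av,v)=\tr(a)\sq(v)$. It follows that $\sq$ vanishes on the rank $n$ summand $\e D$ of $D$. It also vanishes on $\Fil$. For a hyperplane $\KK\subset\e D$, the module $\KK^\perp/\KK$ has coordinates in which $\sq=xy$ and $\e D/\KK$ is one axis. The other axis is the only isotropic line complementary to the first. Let $\Fil(\KK)=\KK+\langle f\rangle$ be its preimage. It is $O_F$-stable: we have $\KK=\e D\cap f^\perp$, and $\beta(\e f,f)$ is a multiple of $\sq(f)=0$. Hence the $\Fil(\KK)$ are exactly the stable, totally isotropic summands $\Fil$ of rank $n$ for which $\e(D/\Fil)$ is a summand of rank one.

Over $O'$, the intersection $\KK=\Fil\cap\,\e D$ is a hyperplane by the signature condition. Since $O'$ is a domain, the isotropic line $\Fil/\KK$ must be the second axis. So $\e\Lie X$ is a summand of rank one.

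\emph{Step 3.} Let $\mathrm{Def}$ be the functor of those deformations of $(X,\iota,\beta)$ over Artin $\Ob$-algebras which admit such a $\sq$ and for which $\e\Lie X$ is a summand of rank one. Take a point over $R_0$ and a small extension $R_1\to R_0$ with kernel $\fa$. Give $\fa$ the trivial divided powers. Then $W(\fa)=\fa\oplus\mathbf VW(\fa)$, $\sigma$ kills $W(\fa)$, and $\mathbf V^{-1}$ extends by zero on $\fa$ to a map $\sigma_1$. By \cite[Theorem 44]{Zi}, the display lifts uniquely to a display $P$ for $R_1/R_0$. So do $\iota$ and $\beta$, and lifts of $X$ correspond to lifts of $\Fil$.

We adapt Zink's argument to show that $\sq$ has a unique lift with $\sq\circ\mathbf F_1=\sigma_1\circ\sq$. Choose a normal decomposition with bases $l_i\in Q$ and $t_j$. A lift of $\sq$ has blocks of coefficients $(\sq_{ll},\sq_{lt},\sq_{tt})$. Send it to the lift whose coefficients in the basis $\mathbf F_1l_i,\mathbf Ft_j$ are $(\sigma_1\sq_{ll},\sigma\sq_{lt},p\sigma\sq_{tt})$. We want a fixed point of this affine map. Its linear part acts on forms with coefficients in $W(\fa)$, and sees only the $ll$-block. On this block it is $\sigma_1$ followed by substitution with the matrix $b$ of the $\mathbf F_1l$-coordinates of the $l_i$. The display is nilpotent, so a product $\sigma^m(b)\cdots\sigma(b)b$ has image zero over $\kappa$. Its entries then kill $W(\fa)$. So the linear part is nilpotent, and there is exactly one fixed point.

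By uniqueness, for quadratic and for bilinear forms, this lift has polar form $\beta$ and satisfies the first identity in \eqref{quad}. It satisfies the second exactly when it vanishes on the lifted $\Fil$. By Step 2, lifts in $\mathrm{Def}$ correspond to lifts of $\KK$. Thus $\mathrm{Def}\simeq\Spf\Ob[[t_1,\dots,t_{n-1}]]$, a closed subfunctor of the deformation functor of $X$. It contains all $O'$-points of $R$. These are Zariski dense, so it contains $\Spf R$, and the two are equal by dimension. In particular, passing to $\mathbb P(\Lie X)$ and normalizing change nothing.
\end{proof}

Now let $L_p$ be arbitrary, and let $X$ be the $p$-divisible group at a $\kappa$-point of $S$. With $\mathbf M$ the covariant Dieudonn\'e module, put
$$\DD=\Hom_{O_F\otimes W}(\mathbf M(E),\mathbf M(X)),\qquad\Phi f=\mathbf Vf\mathbf V^{-1},\qquad M=\DD^\Phi=\Hom_{O_F}(E[p^\infty],X).$$
Let $\fm$ be the kernel of the structure map $O_F\otimes W\to\kappa$, and let $\bar\fm$ be its conjugate. A generator of $\mathbf M(E)$ identifies $\DD$ with $\mathbf M(X)$ and $\Phi\DD$ with $\fm^{-1}\mathbf V\mathbf M(X)$. So $\Phi$ preserves volumes, and
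$$\DD/(\DD\cap\Phi\DD)\simeq\e\Lie X,\qquad\DD/\bar\fm\DD\simeq\e D .$$
The first module has length at most one. If $L_p$ is self-dual and $X$ is supersingular, then $\sq$ corresponds to a unit multiple of $(x,x)$. So $\DD$ is an integral self-dual lattice in $\VV\otimes W$. In particular $\Int$ then vanishes on nonintegral lattices.

\begin{lem}\label{dieu}
(i) Suppose that $X$ is not supersingular. Then $\e\Lie X\neq0$, and $M\otimes W$ is a direct summand of $\DD$. Between two given lattices in $\DD[1/p]$ there are only finitely many $\DD'$ with $\DD'/(\DD'\cap\Phi\DD')$ of length at most one.\\
(ii) Suppose that $X$ is supersingular, $L_p$ is self-dual and $n$ is even. Then $M$ spans a subspace of dimension at least $n/2$ in $\e D$. If $n=2$, then $M\otimes W=\DD\cap\Phi\DD$ and $[M^\vee:M]=p^2$.
\end{lem}
\begin{proof}
(i) We have $\Phi\DD\ne\DD$, so the crystal $(\DD,p\Phi^{-1})$ has Hodge slopes $0,1,\dots,1,2$. If its part of Newton slope $<1$ has rank $r$, the total slope of this part is an integer in $[r-1,r)$. So this break point lies on the Hodge polygon, and likewise the break point at the other end. By \cite[Theorem 1.6.1]{Ka}, $\DD=\DD_-\oplus\DD_0\oplus\DD_+$ with $\DD_0=M\otimes W$, where $\Phi^{\pm1}$ is topologically nilpotent on $\DD_\pm$ with cokernel of length one. Thus $\DD_\pm$ is the module of a one-dimensional formal group, and is unique in its isocrystal up to powers of $\Phi$.

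(ii) This is the chain argument of \cite[2.17]{RZ} and \cite{RTW}. Put $\DD^j=\DD+\dots+\Phi^j\DD$, and let $c\ge1$ be minimal with $\DD^c$ stable. Each $\DD^{j+1}/\DD^j$, $j<c$, has length one, and $\DD^j\cap\Phi\DD^j=\Phi\DD^{j-1}$ for $0<j<c$. Descending induction gives $\pi\DD^c\subset\DD^j$ for all $j$. By duality $\DD^c=M^\vee\otimes W$. So $\pi M^\vee\subset M$, $[M^\vee:M]=p^{2c}$, and $\DD/(M\otimes W)$ has length $c$. If $p$ is ramified, then $2c\le n$. If $p$ is inert, then $c\le n$, and $c$ is odd because $\VV\not\simeq V_p$. In this case the composition factors of $\DD/(M\otimes W)$ lie alternately at $\fm$ and $\bar\fm$, since $\Phi$ exchanges these ideals. In both cases at most $n/2$ factors lie at $\bar\fm$, and $c=1$ if $n=2$.
\end{proof}

For self-dual $L_p$, let $U\subset S$ be the open set where $S$ is smooth, $\e\Lie A=\LL$, and the Kodaira--Spencer map from the tangent bundle to $\mathcal Hom(\KK,\LL)$ is an isomorphism. It contains the generic fiber and, by Proposition \ref{smooth}, the supersingular locus.

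\begin{cor}\label{dim}
Let $L_p$ be self-dual of even rank $n$. The supersingular locus has dimension at most $n/2-1$. If $T>0$ has size $r$, the nonsupersingular part of the special fiber of $\ZZ(T)$ over $U$ has dimension at most $n-1-r$.
\end{cor}
\begin{proof}
Let $\Sigma$ be a reduced irreducible component of $\N_\red$, resp.\ of the second locus. At a closed point of $\Sigma$ consider the lattice $M$, resp.\ the saturation in $M$ of the $r$ given homomorphisms. There are finitely many possibilities for this lattice, and containing a given lattice is a closed condition. So it is constant on a dense open set, and consists of homomorphisms over $\Sigma$. By Lemma \ref{dieu} its span in $\KK$ has dimension at least $n/2$, resp.\ $r$. Tangent vectors to $\Sigma$, viewed in $\Hom(\KK,\LL)$, kill this span.
\end{proof}

\section{Special cycles for a self-dual lattice}

In this section $\Lambda=L_p$ is self-dual. For a projective curve $\CC\subset\N_\red$, Lemma \ref{locconst} shows that $f_\CC(x)=\deg\OO(\ZZ(x))|_\CC$ is a Schwartz function on $\VV$. Fourier transforms are taken with respect to $\psi(\tr(x,y))$.

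\begin{prop}\label{modular}
The function $\widehat f_\CC$ is supported on $\{x\mid(x,x)\in\Z_p\}$.
\end{prop}
\begin{proof}
Let $\varphi$ be an integer valued Schwartz function on $V(\A_f^p)$, and take $K^p$ fixing it. Let $\ZZ(t,\varphi)$ be the divisor on $S$ which counts $x\in\Hom_O(E,A)\otimes\Z_{(p)}$ of norm $t$ with weight $\varphi(x)$. We use the theorem of Borcherds \cite{Bo}, in the form of \cite[Theorem 3.5]{Liu}. It says that for any linear form $l$ on the rational Picard group of the complex fiber, $\sum_{t>0}l(\ZZ(t,\varphi))q^t$ is, after adding a constant, a modular form of weight $n$. This form is fixed by every element of $\mathrm{SL}_2(\Z)$ which fixes $\varphi\otimes1_\Lambda$ in the Weil representation $\omega$.

A vertical prime divisor of the smooth scheme $U$ is a connected component of its special fiber, so it has degree zero on $\CC$. Hence the degree on $\CC$ is a linear form on the rational Picard group of the generic fiber. Extend it to a form $l$ on that of the complex fiber. By \eqref{unif}, the resulting modular form has the same nonconstant coefficients as the theta series
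$$\theta(\varphi\otimes f_\CC)=\sum_{x\in V'}\varphi(x)f_\CC(x)q^{(x,x)}.$$
The weight is positive, so the two are equal.

Put $\gamma_m=\left(\begin{smallmatrix}1&0\\m&1\end{smallmatrix}\right)$. At $p$ it multiplies the Fourier transform by $\psi(-m(x,x))$, so it fixes $1_\Lambda$. Choose $m\in\Z$ so divisible away from $p$ that $\gamma_m$ fixes $\varphi$, and so close to $1$ at $p$ that $\gamma_m$ and $\gamma_1$ agree on $f_\CC$. For $f=\omega(\gamma_1)f_\CC-f_\CC$ we get $\theta(\varphi\otimes f)=0$. This holds for every $\varphi$. Since $V'$ is definite, $\varphi$ can be chosen to isolate any one vector among those of the same norm in the support of $f$. So $f$ vanishes on $V'$, and $f=0$ by density.
\end{proof}

Let $\VV=\VV^\flat\oplus\VV^\perp$ be an orthogonal decomposition with $\dim\VV^\perp=1$. Let $\pr$ be the projection to $\VV^\perp$, and let $\fl_0$ be the lattice of $y\in\VV^\perp$ with $(y,y)\in\Z_p$. For a lattice $B\subset\VV^\flat$ and a function $f$ on lattices in $\VV$, consider the relations
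\begin{equation}\tag{$\mathrm R_B$}
\sum_{M\cap\VV^\flat=B,\ \pr M=\fl}f^\circ(M)=0\qquad\text{for every lattice }\fl\subset\pi\fl_0^\vee .
\end{equation}
Call $B$ \emph{horizontal} if it has a primitive isometric embedding in $\Lambda$.

\begin{prop}\label{Rgeo}
If $B$ is not horizontal, then $\Int$ satisfies $(\mathrm R_B)$.
\end{prop}
\begin{proof}
For $B'\supset B$ in $\VV^\flat$, let $[B']$ be the class, in the Grothendieck group of coherent sheaves on $\ZZ(B)$, of the derived intersection of the divisors given by a basis of $B'$. Put $\mathcal G=\sum\mu(B'/B)[B']$. At a point $\eta$ of the generic fiber of $\ZZ(B)$, let $B_\eta\subset\VV^\flat$ be the lattice of vectors which lift. By Tate's theorem it is primitive in the Tate lattice $\Lambda$, so $B_\eta\ne B$. By Lemma \ref{basic}(ii), $[B']$ has rank one at $\eta$ if $B'\subset B_\eta$, and rank zero otherwise. Hence $\mathcal G$ has rank zero at every $\eta$, and comes from the special fiber of $\ZZ(B)$.

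On this proper scheme let $z$ and $\nu$ be the first Chern classes of $\OO(\ZZ(x))$ and $\PP$. Lemma \ref{basic}(i) gives $z^2=z\nu$ as operators on Chow groups. With $\tau$ the Riemann--Roch map \cite[Chapter 18]{Fu},
$$\chi(\mathcal G\Lt\OO_{\ZZ(x)})=\deg\big((1-e^{-z})\cap\tau(\mathcal G)\big)=\deg\Big(z\cdot\frac{1-e^{-\nu}}{\nu}\cap\tau(\mathcal G)\Big).$$
This is the degree of $z$ on a $1$-cycle independent of $x$. So it equals $f(x)$ for a linear combination $f$ of functions $f_\CC$. For $x\notin\VV^\flat$ we have
$$f(x)=\sum_{B'}\mu(B'/B)\Int(B'+O_Fx)=\sum_{M\ni x,\ M\cap\VV^\flat=B}\Int^\circ(M).$$
For $y\in\VV^\perp$ put $f^\perp(y)=\int_{\VV^\flat}f(u+y)\,du$, with $\vol(B)=1$. By Proposition \ref{modular} its Fourier transform is supported on $\fl_0$, so $f^\perp$ is constant on $\fl_0^\vee$. For $y\ne0$, $f^\perp(y)$ is the sum of $\Int^\circ(M)$ over the $M$ with $M\cap\VV^\flat=B$ and $y\in\pr M$. Thus the sum in $(\mathrm R_B)$ for $\fl=O_Fy$ is $f^\perp(y)-f^\perp(y/\pi)=0$.
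\end{proof}

For $n=2$ the space $\VV$ is the quaternion division algebra $\BB$ with its reduced norm, on which $F$ acts from the right. The integral lattices are the sublattices of $O_\BB$. Each has the form $\langle\pi^au,\pi^bv\rangle$ for an $O_F$-basis $u,v$ of $O_\BB$. If $p$ is ramified, $u$ and $v$ are units. If $p$ is inert, we take them orthogonal, with norms of valuations $0$ and $1$. Put $e_0=1$ and $e_i=p^{i-1}(p+1)$ for $i>0$.

\begin{prop}\label{ranktwo}
(i) If $M=M_0\oplus M_2$ with $M_0$ self-dual of rank $n-2$, then $\Int(M)=\Int(M_2)$.\\
(ii) For $n=2$,
$$\Int\langle\pi^au,\pi^bv\rangle=\sum_{i=0}^a\sum_{j=0}^b\begin{cases}2p^{\min(i,j)}&\text{if $p$ is ramified,}\\ e_{\min(2i,2j+1)}&\text{if $p$ is inert.}\end{cases}$$
\end{prop}
\begin{proof}
(i) On $\ZZ(M_0)$ the perfect pairing $\beta$ splits $X$ as $(M_0\otimes E[p^\infty])\times X'$. By Proposition \ref{smooth}, $\ZZ(M_0)$ is formally smooth of codimension $n-2$. In particular it is flat and equal to the derived intersection. The Tate lattice of $X'$ is self-dual, so $X\mapsto X'$ identifies $\ZZ(M_0)$ with the space $\N$ of rank two.

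(ii) By Lemma \ref{dieu}(ii), every point has $\DD^\Phi=O_\BB$. So $\DD$ corresponds to one of the two isotropic lines in $(O_\BB^\vee/O_\BB)\otimes\kappa$. If $p$ is inert, only one of them is killed by $\fm$, so there is at most one point. If $p$ is ramified, the isometry $x\mapsto\pi x\pi^{-1}$ of $O_\BB$ exchanges the two lines. It therefore suffices to compute at one point.

For a deformation $Y$ of $E[p^\infty]_\kappa$, the Serre construction $X=\Hom_{\Z_p}(O_F,Y)$ has $\Hom_{O_F}(E,X)=\Hom(E,Y)$. It has a quasi-polarization for which $(x,x)$ is the degree form, cf.\ \cite[\S14]{KR2}. Its Tate lattice is $(\mathrm M_2(\Z_p),\det)$, which is self-dual. This gives a closed immersion of the Lubin--Tate space $\Spf\Ob[[t]]$ into $\N$, which is an isomorphism onto a component by Proposition \ref{smooth}. On this component, for $\ord_p(x,x)=m\ge0$, the divisor $\ZZ(x)$ is the scheme of subgroups of order $p^m$ in $E$. It is finite and flat of degree $1+p+\dots+p^m$ over $\Ob$, \cite[6.8.1]{KM}.

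Let $f_x$ be an equation of $\ZZ(x)$. From $o(\pi x)=\bar\pi o(x)$ we get $f_{\pi x}=f_x(\alpha\pi+gf_x)$ with $\alpha$ a unit. The second factor has larger degree than $f_x$, so $g$ is not a unit. Put $\WW_0(x)=\ZZ(x)$ and $\WW_i(x)=\ZZ(\pi^ix)-\ZZ(\pi^{i-1}x)$. Then $\WW_i(x)$ is given by an Eisenstein polynomial for $i\ge1$. By Gross \cite[Proposition 3.3]{Gr}, the endomorphisms of $E[p^\infty]$ modulo $\pi^2$ are $O_F+\pi O_\BB$. Hence $\ZZ(u)\cdot\ZZ(v)=1$. For inert $p$ this shows that $\ZZ(v)$ is Eisenstein too. Consequently, if $\WW_i(u)$ and $\WW_j(v)$ have different degrees, their intersection number is the smaller degree. For inert $p$ the degrees are $e_{2i}\ne e_{2j+1}$, and we are done.

For ramified $p$ the degrees are $p^i$ and $p^j$, and the case $i=j\ge1$ remains. Write $v=wu$, where $w\in O_\BB^\times$ has residue $\bar w\notin\mathbb F_p$. Then $\WW_i(v)=w\WW_i(u)$. The element $w$ acts by $t\mapsto c_0+c_1t+\cdots$, with $c_0\in pW$ and $\bar c_1=\bar w^{\pm(p-1)}\neq1$. In the discrete valuation ring of $\WW_i(u)$, where $t$ is a uniformizer, the translated Eisenstein polynomial is $(c_1^{p^i}-1)t^{p^i}$ plus terms of higher order. So $\WW_i(u)\cdot\WW_i(v)=p^i$.
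\end{proof}

\Part{Part III: Eisenstein series}

\section{Representation densities}

\subsection{}
Let $Q$ be a hermitian lattice and $\Omega=\xi+Q^m$ a coset. For nonsingular $T$, let $\alpha(\Omega,T)$ be the density at $T$ of the image of the probability measure on $\Omega$ under $x\mapsto(x,x)$. Here the lattice of integral forms has volume one. If $T$ is a Gram matrix of $M$, we write $\alpha(Q,M)=\alpha(Q^m,T)$. Let $g_\Omega(b)$ be the mean of $\psi(\tr b(x,x))$ over $\Omega$. Integrating first over the $f$-coordinates gives $g_{H^m}(b)=[bO_F^m+O_F^m:O_F^m]^{-1}$. Put
\begin{equation}\label{whit}
\alpha(\Omega,T;s)=\int_{\Herm_m(F)}\psi(-\tr bT)\,g_\Omega(b)\,g_{H^m}(b)^s\,db .
\end{equation}
For an integer $s=r\ge0$ this is the density with $Q$ replaced by $Q\oplus H^r$. That density is constant on a neighborhood of $T$ independent of $r$, namely an orbit of an open subgroup of $\GL_m(O_F)$. So the integral may be taken over a fixed lattice, and is a polynomial in $p^{-s}$. We write $\alpha'$ for its derivative at $s=0$. For $Q=L_p$ and $m=n$ it is the Whittaker integral of \cite[\S10]{KR2}, up to a nonzero factor independent of $T$, $\xi$ and $s$. This fixes our normalization of $s$. The same definitions apply at split primes.

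Let $\Lambda$ be self-dual of rank $N$, and let $M$ have rank $m$. Let $\alpha^\circ(\Lambda,M)$ be the density of primitive embeddings. For a primitive nondegenerate $B\subset M$, let $\alpha^B(\Lambda,M)$ be the density of the embeddings which are primitive on $B$. Sorting embeddings by the saturation of their image gives
\begin{equation}\label{prim}
\alpha^B(\Lambda,M)=\sum_{M'\supset M,\ B\text{ primitive in }M'}[M':M]^{m-N}\alpha^\circ(\Lambda,M').
\end{equation}
For $B=0$ this is a formula for $\alpha$. Thus $\alpha^\circ$ and $\alpha^B$ also interpolate to polynomials in $p^{-s}$.

Let $\fS_i$ be the group of forms $\phi+\phi^*$ on $M$, with $\phi$ sesquilinear and $\pi^i\fd^{-1}$-valued. Then $\fS_0$ consists of the integral forms. The quotient $\fS_0/\fS_1$ is the space of hermitian forms on $M/\pi M$ if $p$ is inert. If $p$ is ramified, it is the space of alternating forms, via $\delta(x,y)\bmod\pi$. We call the class of a form in $\fS_0/\fS_1$ its reduction. The next lemma is in the spirit of \cite{CY}.

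\begin{lem}\label{hensel}
Let $M$ be integral.\\
(i) $\alpha^\circ(\Lambda,M)$ is $[\fS_0:\fS_1](\Np)^{-mN}$ times the number of injective isometries $M/\pi M\to\Lambda/\pi\Lambda$.\\
(ii) The primitive isometric embeddings $M\to\Lambda$ form at most one orbit under $\UU(\Lambda)$. Self-dual lattices of equal rank are isometric.
\end{lem}
\begin{proof}
Let $j:M\to\Lambda$ be linear and primitive, and let $\phi\in\pi^i\Hom(M,\Lambda)$, $i\ge1$. Replacing $j$ by $j+\phi$ changes the induced form by $(\phi x,jy)+(jx,\phi y)$ modulo $\fS_{2i}\subset\fS_{i+1}$. Since $\Lambda$ is self-dual, $(\phi x,jy)$ runs over all sesquilinear forms with values in $\pi^i\fd^{-1}$. By successive approximation, the forms induced by $j+\pi\Hom(M,\Lambda)$ are equidistributed in a coset of $\fS_1$. This gives (i), and also the last assertion, since nondegenerate reductions of equal rank are isometric.

Let $j,j'$ be primitive isometries. By Witt's theorem over the residue field there is $g\in\GL(\Lambda)$ with $gj=j'$ which preserves the reduction. Its defect from being an isometry lies in some $\fS_i$, $i\ge1$, and vanishes on $jM\times jM$. So it can be removed modulo $\fS_{i+1}$ by a $\phi$ which vanishes on $jM$. Iterating gives (ii).
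\end{proof}

Let $B\subset\Lambda$ be primitive and nondegenerate, with orthogonal complement $B'$. Then $\Lambda$ is the graph of an isomorphism $B^\vee/B\simeq B'^\vee/B'$. Suppose that $M=B+\sum_{i=1}^rO_F(b_i+x_i)$, where $b_i\in B^\vee$ and the $x_i\perp B$ have nonsingular Gram matrix $T$. Let $b_i'$ correspond to $b_i$. Then
\begin{equation}\label{factor}
\alpha^B(\Lambda,M)=\alpha^\circ(\Lambda,B)\,\alpha(b'+B'^r,T).
\end{equation}
Indeed, by (ii) we may fix the embedding of $B$. The projection of a random vector of $\Lambda$ to $B^\vee$ is uniformly distributed. Given that it is $b_i$, the other projection is uniformly distributed in $b_i'+B'$.

\subsection{}
Now let $\Lambda=L_p$ be self-dual. For a lattice $M\subset\VV$ all densities by $\Lambda$ vanish at $s=0$. Put
$$\partial(M)=\frac{\alpha'(\Lambda,M)}{\alpha(\Lambda,\Lambda)\log\Np}.$$
By \eqref{prim}, $\partial^\circ$ is given by the same formula with $\alpha^\circ$ in the numerator.

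\begin{prop}\label{Rana}
If $B$ is not horizontal, then $\partial$ satisfies $(\mathrm R_B)$.
\end{prop}
\begin{proof}
We may assume that $B$ is integral. Let $\Lambda_0$ be self-dual of rank $n-2$. For large $r$ write $\Lambda\oplus H^r=\widetilde B\oplus\Lambda_1$, using \eqref{glue}. Then $\Lambda_0\oplus\Lambda_1\simeq H^r$, and the complement of $B$ is $B^-\oplus\Lambda_1$. For $0\neq y\in\VV^\perp$, sum \eqref{factor} over the lattices $B+O_F(b+y)$, $b\in B^\vee/B$, and use \eqref{prim}. This gives
$$\sum_{M\cap\VV^\flat=B,\ \pr M\ni y}[\pr M:O_Fy]^{-2s}\alpha^\circ(\Lambda,M;s)=[B^\vee:B]\,\alpha^\circ(\Lambda,B;s)\,a(y,s),$$
$$a(y,s)=\int_{\Q_p}\psi(-b(y,y))\,\frac{g_{B^\vee}(-b)}{g_{\Lambda_0}(b)}\,g_H(b)^s\,db .$$
Both sides are polynomials in $p^{-s}$, so the identity holds for all $s$. By hypothesis $\alpha^\circ(\Lambda,B;0)=0$. So the derivative of the left side at $0$ is a constant multiple of $a(y,0)$. As in Proposition \ref{Rgeo}, it suffices to prove that $a(y,0)$ is constant on $\fl_0^\vee\smallsetminus0$. Since it is $O_F^\times$-invariant, it is enough to show that its mean over a lattice $\fl\subset\fl_0^\vee$ is independent of $\fl$.

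For a lattice $Q$ of rank $m$, Weil's formula \cite{We} reads
$$g_Q(b)=\gamma\,\chi(b)^m|b|^{-m}\int_{Q^\vee}\psi(-(x,x)/b)\,dx .$$
Here $\chi$ is the character of $F/\Q_p$, the measure is self-dual, and the root of unity $\gamma$ depends only on $Q\otimes\Q_p$. In particular $|g_{\Lambda_0}(b)|=\max(1,|b|)^{2-n}$, and $g_{B^\vee}(-b)/g_{\Lambda_0}(b)$ is square integrable. By Parseval's formula the mean is $\int g_{B^\vee\oplus\fl}(-b)g_{\Lambda_0}(b)^{-1}db$, which converges absolutely. Apply Weil's formula to both factors. The characters cancel, because the ranks differ by two. With $c=1/b$ the mean becomes, up to a constant independent of $\fl$,
$$\int_{\Q_p}g_{\Lambda_0}(-c)^{-1}\int_{B\oplus\fl^\vee}\psi(c(x,x))\,dx\,dc .$$
The function $g_{\Lambda_0}$ is $\Z_p$-periodic. Averaging over $c+\Z_p$ therefore restricts the inner integral to the $x$ with $(x,x)\in\Z_p$. Since $\fl^\vee\supset\fl_0$, these form the lattice $B\oplus\fl_0$, which is independent of $\fl$.
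\end{proof}

\begin{prop}\label{hor}
If $M$ contains a horizontal lattice, then $\Int(M)=\partial(M)$.
\end{prop}
\begin{proof}
We may assume that $M$ is integral. The reduction of a horizontal lattice is a hyperplane in a nondegenerate space, so it contains a nondegenerate subspace of dimension $n-2$. Hence $M=M_0\oplus M_2$ with $M_0$ self-dual of rank $n-2$. Formula \eqref{factor} with $B=M_0$ gives $\partial(M)=\partial(M_2)$. So we may take $n=2$.

Count embeddings one vector at a time in Lemma \ref{hensel}(i). For $M\subset O_\BB$ one finds $\alpha^\circ(\Lambda,M;s)/\alpha(\Lambda,\Lambda;s)=1-p^{-2s}$, with an extra factor $1+p^{1-2s}$ when $p$ is inert and $M$ contains no unit. So $\partial^\circ(M)=2$ for ramified $p$. For inert $p$, $\partial^\circ(M)$ is $1$ if $M$ contains a unit and $p+1$ otherwise.

The lattices between $\langle\pi^au,\pi^bv\rangle$ and $O_\BB$ are the $\langle\pi^iu,\pi^{b-j}v+cu\rangle$, with $0\le i\le a$, $0\le j\le b$, and $c\in O_F/\pi^i$ killed by $\pi^j$. For ramified $p$ the pair $(i,j)$ contributes $2p^{\min(i,j)}$. For inert $p$ it contributes $1$ if $i=0$. It contributes $(p^{2i}-p^{2i-2})+(p+1)p^{2i-2}=e_{2i}$ if $0<i\le j$, and $(p+1)p^{2j}=e_{2j+1}$ if $j<i$. This agrees with Proposition \ref{ranktwo}.
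\end{proof}

\Part{Part IV: Arithmetic intersection numbers}

\section{The self-dual case}

\begin{theo}\label{selfdual}
If $L_p$ is self-dual, then $\Int(M)=\partial(M)$ for every lattice $M\subset\VV$.
\end{theo}
\begin{proof}
The function $f=\Int-\partial$ is $G$-invariant and vanishes on nonintegral lattices. By Propositions \ref{Rgeo}, \ref{Rana} and \ref{hor} it satisfies $(\mathrm R_B)$ for every $B$. Suppose that $f^\circ\ne0$. Among the lattices of one fixed volume with $f^\circ(M)\ne0$, choose $M$ and $w\in M^\vee$ with $|(w,w)|$ as large as possible. Then $w$ is primitive. Also $|(w,w)|>1$, since $\VV$ contains no self-dual lattice. Take $\VV^\perp=Fw$, $B=M\cap\VV^\flat$ and $\fl=\pr M=(O_Fw)^\vee$. Then $\fl\subset\pi\fl_0^\vee$. We show that every $M'$ in the relation $(\mathrm R_B)$ with $f^\circ(M')\ne0$ lies in the $G$-orbit of $M$. The relation then says that a positive multiple of $f^\circ(M)$ vanishes, a contradiction.

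Such an $M'$ has the same volume as $M$, and
$$M'^\vee=\{u+aw\mid u\in B^\vee,\ a\in\phi'(u)\}$$
for a homomorphism $\phi':B^\vee\to F/O_F$. Let $\phi$ correspond to $M$. By maximality, $(u,u)/(w,w)+\Nm(a)\in\Z_p$ for all $a\in\phi'(u)$, and likewise for $\phi$. Varying $a$ in its coset shows that $a\in\fd^{-1}$. Moreover $\Nm\phi'(u)\equiv\Nm\phi(u)$ modulo $\Z_p$. Since $\Nm(a)\in\Z_p$ only for $a\in O_F$, the maps $\phi$ and $\phi'$ have the same kernel. So they have the same image $\pi^{-j}O_F/O_F$, where $0\le j\le e=\ord_\pi\fd$, and $\phi'=c\phi$ for a unit $c$. If $j=0$, then $M'=M$.

Otherwise $p$ is ramified and $\Nm(c)\equiv1\bmod p^j$. The norm is injective on the $i$-th graded piece of the unit filtration for $i<e-1$, and it maps $1+\pi^eO_F$ onto $1+p^e\Z_p$, \cite[V, \S3]{Se}. Hence $c\in c_1(1+\pi^jO_F)$ for some $c_1$ of norm one, and $\phi'=c_1\phi$. The isometry which is $1$ on $\VV^\flat$ and $c_1$ on $\VV^\perp$ carries $M$ to $M'$.
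\end{proof}

\section{Arbitrary lattices}

Put $d_p=[K_p:K'_p]$. For a basis $x$ of $V'$ with Gram matrix $T$, and for $\xi\in(L^\vee)^n$, put
$$\Int^\dia(x,\xi)=\chi\big(\N',\OO_{\ZZ^\dia(x_1+\xi_1')}\Lt\cdots\Lt\OO_{\ZZ^\dia(x_n+\xi_n')}\big).$$

\begin{theo}\label{exact}
For every $L$,
$$\Int^\dia(x,\xi)\log\Np=d_p\,\frac{\alpha'(\xi+L_p^n,T)}{\alpha(L_p,L_p)} .$$
\end{theo}
\begin{proof}
If $L_p$ is self-dual, then $\N'=\N$ and this is Theorem \ref{selfdual}. Otherwise $\Lambda=L_p^\dia$ is self-dual of rank $2n$. Put $B=L_{1,p}$. Let $S^\dia$ be the scheme for $L^\dia$ with a neat level $K^{\dia p}$, let $U\subset S^\dia$ be as in section 4, and take $K^p=K^{\dia p}\cap\UU(V)(\A_f^p)$. Let $Y\to S^\dia$ classify the embeddings of $L_1$ in $\Hom_O(E,A^\dia)\otimes\Z_{(p)}$ which the level structure matches with $V_1\subset V\oplus V_1$. There is a proper map $f:S'\to Y$. By Lemma \ref{hensel}(ii), it identifies the generic fiber of $S'$ with the part of that of $Y$ where $B$ is primitive in the Tate lattice.

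By Corollary \ref{dim} in rank $2n$, both the supersingular and the nonsupersingular part of the special fiber of $Y$ over $U$ have dimension at most $n-1$. For $B'\supset B$ in $V_{1,p}$, let $Y_{B'}\subset Y$ be the locus where $B'$ consists of homomorphisms. It is locally cut out by $n$ divisors in the regular scheme $U$ of dimension $2n$. So it is a complete intersection there, and equals the derived intersection. The class
$$[Rf_*\OO_{S'}]-\sum_{B'}\mu(B'/B)[\OO_{Y_{B'}}]$$
vanishes on the generic fiber. Over $U$ it therefore comes from dimension at most $n-1$. Put $M=B+\sum O_F(x_i+\xi_i')$. Lemma \ref{small}, the projection formula and Theorem \ref{selfdual} for $\Lambda$ give
$$\Int^\dia(x,\xi)=\sum_{B'}\mu(B'/B)\,\partial(B'+M)=\sum_{M'\supset M,\ B\text{ primitive in }M'}\partial^\circ(M').$$
By \eqref{prim} and \eqref{factor}, the last sum is
$$\frac{\alpha^\circ(\Lambda,B)\,\alpha'(\xi+L_p^n,T)}{\alpha(\Lambda,\Lambda)\log\Np}.$$
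Finally apply \eqref{prim} and \eqref{factor} to $B\oplus L_p$. They show that $\alpha^\circ(\Lambda,B)\alpha(L_p,L_p)/\alpha(\Lambda,\Lambda)$ is the number of self-dual overlattices of $B\oplus L_p$ in which $B$ is primitive. By Lemma \ref{hensel}(ii) these form one $K_p$-orbit, with stabilizer $K'_p$. So their number is $d_p$.
\end{proof}

\begin{theo}\label{finite}
For every $L$ there are finitely many integral lattices $M_j\subset\VV$ and $c_j\in\Q$ such that, for all lattices $M\subset\VV$,
$$\Int(M)=\frac{\alpha'(L_p,M)}{\alpha(L_p,L_p)\log\Np}+\sum_jc_j\cdot\#\{M'\supset M\mid M'\simeq M_j\}.$$
\end{theo}
\begin{proof}
We may assume that $L_p$ is not self-dual, and we keep the notation of the last proof. Write $\ZZ(x)$ also for its pullback to $\N'$. The class of the derived direct image of $\OO_{S'}$ on $S$ differs from $d_p[\OO_S]$ by a class of dimension at most $n-1$. By Lemma \ref{small}, for a rational basis $x$ of $M$, the intersection number of the $\ZZ(x_i)$ on $\N'$ is $d_p\Int(M)$. We must study
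$$\theta(x)=\Int^\dia(x,0)-d_p\Int(M).$$
By Theorem \ref{exact} and Lemma \ref{basic}(iii), it depends only on the $G$-orbit of $M$. We extend it accordingly to all bases of $\VV$.

There is a fixed $m$ with $\ZZ(y)\subset\ZZ^\dia(y)\subset\ZZ(p^my)$ for all $0\neq y\in\VV$. So $\mathcal E(y)=\ZZ^\dia(y)-\ZZ(y)$ is an effective Cartier divisor on $\N'$. It is vertical, since $L_p$ is primitive in $\Lambda$.

\emph{Step 1: for rational $y$, $\mathcal E(y)$ is supported on $\N'_\red$.} First, $f$ is quasi-finite on the nonsupersingular part of the special fiber. Indeed, a point of $Y$ determines $A$ up to a bounded $p$-isogeny. By Lemma \ref{dieu}(i) this leaves finitely many $A$, and each determines $\LL=\e\Lie A$. Now both divisors are branches of global cycles. So a component of $\mathcal E(y)$ is a branch of a component of the special fiber of $S'$, of dimension $n-1$. Along it $A^\dia$ receives the $n+1$ independent homomorphisms given by $L_1$ and $y$. If it were not supersingular, Corollary \ref{dim} would bound its dimension by $2n-1-(n+1)=n-2$.

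\emph{Step 2: the multiplicities are Schwartz functions.} Let $\Sigma$ be a component of $\N'_\red$ of dimension $n-1$. Let $a(y)$ and $a^\dia(y)$ be its multiplicities in $\ZZ(y)$ and $\ZZ^\dia(y)$, and put $m_\Sigma=a^\dia-a$. For $i\ge1$ the sets $\{a\ge i\}$ and $\{a^\dia\ge i\}$, with $0$ added, are lattices. So $m_\Sigma$ has bounded support and is locally constant away from $0$. Let $j$ be the order of vanishing along $\Sigma$ of the map $\LL\to\LL^\dia$ induced by $A\to A^\dia$. This map carries the obstruction for $A$ to the obstruction for $A^\dia$. Computing modulo the square of the ideal of $\ZZ(y)$, we get
$$\min(a^\dia(y),2a(y))=\min(a(y)+j,2a(y)).$$
So $m_\Sigma(y)=j$ as soon as $a(y)>j$, and $m_\Sigma$ extends to a Schwartz function on $\VV$.

\emph{Step 3.} Replace the $\ZZ^\dia(x_i)$ by the $\ZZ(x_i)$ one at a time. The components of $\N'_\red$ are projective, and finitely many of them meet $\ZZ^\dia(M)$. By Step 1,
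$$\theta(x)=\sum_\Sigma\sum_{i=1}^nm_\Sigma(x_i)\,\big(\ZZ(x_1)\cdots\ZZ(x_{i-1})\cdot\ZZ^\dia(x_{i+1})\cdots\ZZ^\dia(x_n)\cdot\Sigma\big).$$
By Step 2 and Lemma \ref{locconst}, the term for $\Sigma$ is a Schwartz function on $\VV^n$. The group $\Gamma$ permutes the $\Sigma$ freely, with finitely many orbits. So $\theta(x)=\sum_{\gamma\in\Gamma}\varphi(\gamma^{-1}x)$ for a rational valued Schwartz function $\varphi$. Both sides are locally constant on bases, so this holds for all bases of $\VV$. Since $\theta$ is $G$-invariant,
$$\theta(x)=\vol(\Gamma\backslash G)^{-1}\int_G\varphi(g^{-1}x)\,dg .$$
Since $\theta$ is $\GL_n(O_F)$-invariant, we may average $\varphi$ over this group. Two $n$-tuples generating the same submodule of a finite $O_F$-module are $\GL_n(O_F)$-equivalent. So $\varphi$ is now a finite rational combination of characteristic functions of sets $M_j^n$, with $M_j$ a lattice. The orbital integral of such a function is a rational multiple of $\#\{M'\supset M\mid M'\simeq M_j\}$.

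Together with Theorem \ref{exact} this gives the formula. Take the $M_j$ pairwise nonisometric and the $c_j$ nonzero. Since $\theta$ vanishes on nonintegral lattices, evaluating at a nonintegral $M_j$ of largest volume shows that there is no such $M_j$.
\end{proof}

\section{Proof of the main theorems}

Let $T>0$, and let $V_T$ be $k^n$ with the form $T$. The Fourier coefficient factors as in \cite[\S\S8--9]{KR2}:
$$E_T(z,s,\xi)=W_{T,\infty}(z,s)\prod_\ell w_\ell\,\alpha(\xi+L_\ell^n,T;s),\qquad W_{T,\infty}(z,0)=c_\infty q^T .$$
Here $c_\infty\neq0$ is independent of $T$, and the $w_\ell$ are the nonzero factors mentioned after \eqref{whit}. Put $\mathbf A(s)=\prod_\ell w_\ell\,\alpha(L_\ell,L_\ell;s)$. Up to finitely many factors it is $\prod_{i=1}^nL(2s+i,\chi^i)^{-1}$, and it is holomorphic and nonzero at $0$. Put
\begin{equation}\label{const}
C=\frac{w_k}{h_k}\,c_\infty\,\mathbf A(0),\qquad\rho_\ell(s)=\frac{\alpha(\xi+L_\ell^n,T;s)}{\alpha(L_\ell,L_\ell;s)} .
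\end{equation}
Almost all $\rho_\ell$ are $1$.

The number of primes with $V_{T,\ell}\not\simeq V_\ell$ is odd, and $\rho_\ell(0)=0$ at each of them. If there is more than one, then $E'_T(z,0,\xi)=0$ and $V_T$ is none of the $V^{(p)}$. The cycles are then empty and all $r_{\rm gen}(T,L_{p,j})$ vanish. So assume that $V_T=V^{(p)}$. Then
$$E'_T(z,0,\xi)=C\,\frac{h_k}{w_k}\,\rho_p'(0)\prod_{\ell\ne p}\rho_\ell(0)\cdot q^T .$$
The group $\UU(V')(\Q)$ acts simply transitively on the tuples $x$ with Gram matrix $T$. Fix one. By uniformization, summed over the curves $E$,
$$\degh\ZZ^\dia(T,\xi)=\frac{h_k}{w_k}\Int^\dia(x,\xi)\log\Np\cdot\prod_{\ell\ne p}\#\{g\in\UU(V_\ell)/K'_\ell\mid g^{-1}x\in\xi+L_\ell^n\}.$$
In rank $n$, the density attached to a Schwartz function is its orbital integral for a Haar measure independent of $T$, \cite[\S10]{KR2}. For this measure $\alpha(L_\ell,L_\ell)$ is the volume of $K_\ell$. So the factor at $\ell$ is $[K_\ell:K'_\ell]\rho_\ell(0)$. By Theorem \ref{exact}, $\Int^\dia(x,\xi)\log\Np=d_p\rho_p'(0)$. This proves Theorem \ref{main}.

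In the same way, with $\xi=0$ and $M$ the $O_F$-span of $x$,
$$\degh\ZZ(T)=\frac{h_k}{w_k}\Int(M)\log\Np\cdot\prod_{\ell\ne p}\rho_\ell(0).$$
Apply Theorem \ref{selfdual} if $p\nmid[L^\vee:L]$, and Theorem \ref{finite} otherwise. Let $L_{p,j}\subset V^{(p)}$ be $M_j$ at $p$ and $L$ elsewhere. Then $\#\{M'\supset M\mid M'\simeq M_j\}\prod_{\ell\neq p}\rho_\ell(0)$ is the number of lattices in the genus of $L_{p,j}$ which contain $x$. This is $r_{\rm gen}(T,L_{p,j})$. The lattices attached to other primes do not represent $T$. This proves Theorem \ref{mainKR}. \qed

\Part{Part V: Examples}

\section{Unimodular lattices}

The generic fiber of the stack of \cite{KR2} is the disjoint union of the $M_L$ over the genera of unimodular lattices of signature $(n-1,1)$. That stack is smooth over $O[\Delta^{-1}]$, so it agrees there with $\coprod\M_L$. Theorem \ref{mainKR} thus gives its intersection numbers for all $T>0$ and all $k$, after the modification of 2.1 at the primes dividing $\Delta$. Correction terms occur only at these primes.

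\begin{cor}
Let $L$ be unimodular and $V_T\simeq V^{(p)}$ with $p$ inert, where $p=2$ is allowed. If the diagonal blocks $T_1,\dots,T_r$ of $T$ are non-degenerate in the sense of \cite{KR2}, then
$$E_T'(z,0,0)=C\cdot\chi\big(\ZZ(T),\OO_{\ZZ(T_1)}\Lt\cdots\Lt\OO_{\ZZ(T_r)}\big)\log\Np\cdot q^T .$$
\end{cor}
\begin{proof}
Near $p$ each $\ZZ(T_i)$ is locally a complete intersection of special divisors. So the right side is $C\,\degh\ZZ(T)\,q^T$.
\end{proof}

Thus the hypothesis $p>2$ can be dropped from \cite[Conjecture 11.10]{KR2}.

Finally let $k=\Q(i)$, and let $L$ be unimodular with all $(x,x)$ even, that is, of type II in the sense of \cite{KR2}. The correction at $2$ cannot be omitted in general. For $n=2$ the cycle $\ZZ(O_\BB)$ is empty, because the form on $O_\BB$ is not $O_F$-valued. On the other hand, subtracting a form in $2\fS_0$ from that of $O_\BB$ leaves a maximal integral lattice with zero reduction. So Lemma \ref{hensel} gives $\alpha(L_2,O_\BB;s)=(1-2^{-2s})(1-2^{2-2s})$, whose derivative at $0$ is not zero. However, for any $n$, halving the form makes $L$ self-dual at every prime, and only reindexes the cycles. With the Eisenstein series of the halved lattice, Theorem \ref{mainKR} therefore holds on these components with no correction term.

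\end{document}
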